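# Ulam's method on uniformly hyperbolic sets: a sharp threshold for escape rates and natural measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Escape rates and natural measures of chaotic saddles are commonly computed from the dominant eigenvalue and eigenvectors of Ulam's matrix, with the grid as the only source of noise. We determine when this is correct. For every mixing hyperbolic basic set, almost every smooth grid and every continuous weight, the logarithm of the dominant eigenvalue has upper limit $\max\{P,q\}$ as the mesh tends to zero. Here $P$ is the topological pressure and $q$ is a new quantity, the pinning exponent, which measures how well the grid can hold the chain near one orbit. If $q<P$, the eigenvalues converge and, for Hölder weights, the quasi-ergodic measures converge to the equilibrium state. If $q>P$, the eigenvalue is wrong for a set of resolutions of positive density. Failure occurs for suitable weights on every such basic set, and without weights on an open set of horseshoes. For Hölder weights, passing to a high iterate of the map always restores convergence.

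## 1. Introduction

Trajectories that linger near a non-attracting chaotic set are described by an escape rate and by the natural measure of Kantz and Grassberger [KG]. For a hyperbolic basic set $\Lambda$ of a diffeomorphism $T$, these are given by the pressure and the equilibrium state of $-\log|\det DT|_{E^u}|$.

Bassols Cornudella and Castro [BC], following their work with Lamb on expanding repellers [BCL], proved that both are zero-noise limits. One perturbs $T$ by smooth random maps, weights the process by $e^\phi$, and conditions it to stay near $\Lambda$. The product of the dominant left and right eigenvectors is a *quasi-ergodic measure*, and it converges to the equilibrium state of $\phi-\log|\det DT|_{E^u}|$. They propose this as a way of computing natural measures without sampling long-lived trajectories.

A computation needs a finite matrix. The usual choice is Ulam's matrix of transition probabilities between the cells of a grid [U], applied directly to $T$ (see, for instance, [ES]). This chain is a small random perturbation of $T$, but it is not generated by smooth random maps, and [BC] does not apply to it.

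For piecewise expanding interval maps, Ulam's method was justified by Li [L], and in the presence of holes by Bahsoun [Ba] and by Bose, Froyland, González-Tokman and Murray [BFGM]. With a stable direction, the available theorems change the method. Froyland [F1, F2] uses Markov partitions. Kifer [Ki], Dellnitz and Junge [DJ], and Blank, Keller and Liverani [BKL] add noise on a scale much larger than the cells. Crimmins and Froyland [CF] replace cells by Fourier modes. On the negative side, Blank and Keller [BK] found that small perturbations of interval maps can localise at periodic turning points. The closest antecedent of our failure result is [BKL], which exhibits spurious eigenvalues of Ulam's matrix for an Anosov map and lists the unsmoothed method among its open questions.

In this paper we treat the unsmoothed method on an arbitrary mixing basic set, for almost every smooth image of the cubic grid. The outcome differs from that of [BC]. The grid selects the correct equilibrium state on one side of a threshold, and on the other side even the escape rate is wrong.

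### 1.1. Ulam chains and quasi-ergodic measures

Consider a partition of the phase space into cells $Q$ with marked points $x_Q\in Q$, an open set $V$, and a continuous function $\phi$. *Ulam's matrix* is

$$A(Q,Q')=e^{\phi(x_Q)}\,\frac{\operatorname{Leb}(Q\cap T^{-1}Q')}{\operatorname{Leb}(Q)},\qquad Q,Q'\subset V. \tag{1.1}$$

The *weight* of a sequence of cells is the product of the corresponding entries. A *path* is a sequence all of whose entries are positive.

**Definition 1.1.** Let $\lambda>0$ be the spectral radius of $A$. Choose a communicating class on which $A$ has spectral radius $\lambda$, and let $u,v$ be its left and right Perron vectors, with $\sum u_Qv_Q=1$. We call $\nu=\sum_Q u_Qv_Q\operatorname{Leb}_Q$ a *quasi-ergodic measure* of $A$. Here $\operatorname{Leb}_Q$ is normalised volume on $Q$.

This is the finite counterpart of the measure in [BC]. Our results hold for every choice of class.

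### 1.2. Pinning and averaging

Near an orbit, the chain sees the derivative of $T$ and the positions of the orbit inside the cells, which we call *phases*. Averaged over the phases, the probability of following the orbit decays like the inverse unstable Jacobian, as it does for smooth noise. For particular phases it can be exponentially larger. The sum over all orbits therefore has two competing contributions: the average, which gives the pressure, and the best single orbit with its best phases, which gives the pinning exponent.

The main difficulty is that one grid is used at all times, so a returning orbit meets phases it has already seen. Such a return, however, nearly repeats an earlier piece of orbit and carries no entropy. This leads to the upper bound. The matching lower bounds come from high moments of a trace and from a closing lemma for the phases.

Several ideas are borrowed. The comparison of a random sum with its mean follows the theory of directed polymers on trees [DS]. The notion of "almost every" is that of prevalence [HSY], and the separation of simple from recurrent orbits recalls [KH]. The closing lemma is an analogue of the Berger–Wang theorem [BW]. Generic equidistribution of grid positions also underlies the study of round-off errors in [G].

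Section 2 contains the setting, the results and examples. Section 3 studies the linearised chain, Section 4 averages over the grid, and Section 5 completes the proofs.

## 2. Setup, results and examples

### 2.1. The deterministic dynamics

Let $M=\mathbb R^d/\mathbb Z^d$. Only a neighbourhood of $\Lambda$ matters, so bounded domains of $\mathbb R^d$ are covered by rescaling.

**Hypothesis H.** $T:M\to M$ is a $\mathcal C^2$ diffeomorphism, and $\Lambda$ is an infinite, topologically mixing, locally maximal hyperbolic set. The open set $V\supset\Lambda$ satisfies $\Lambda=\bigcap_{j\in\mathbb Z}T^j(\overline V)$.

We write $z_j=T^jz$, and $S_m$ for Birkhoff sums. Put

$$J^u=|\det DT|_{E^u}|,\qquad \Phi=\phi-\log J^u,\qquad P=P(\phi)=P_{\rm top}(T,\Lambda,\Phi).$$

The letter $C$ denotes constants that may change from line to line. We use the following standard facts [B1, B2, KaH].

**(F1)** For small $\alpha$, every bi-infinite $\alpha$-pseudo-orbit in $\overline V$ is within $C\alpha$ of an orbit in $\Lambda$. There are $\delta>0$ and $\zeta<1$ such that two orbits in $\Lambda$ which are $\delta$-close for $0\le j\le m$ are $C\zeta^{\min(j,m-j)}$-close at time $j$. The map $T|_\Lambda$ has the specification property.

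**(F2)** For Hölder $\phi$, the potential $\Phi$ has a unique equilibrium state $\mu_\phi$, and its entropy is positive. For continuous $\psi$, the function $t\mapsto P(\phi+t\psi)$ has derivative $\mu_\phi(\psi)$ at $0$.

**(F3)** Let $\phi$ be Hölder and let $E_j$ be a maximal $(j,\delta/4)$-separated subset of $\Lambda$. Then $\#E_j\le e^{Cj}$, and the values of $S_j\Phi$ on $\delta$-close orbit segments differ by at most $C$. Moreover, for all $j$ and all large $n$,

$$\sum_{z\in E_j}e^{S_j\Phi(z)}\le Ce^{jP},\qquad \sum_{z\in\Lambda,\ T^nz=z}e^{S_n\Phi(z)}\ge C^{-1}e^{nP}.$$

### 2.2. The grids and the pinning exponent

A *grid* is a $\mathcal C^\infty$ diffeomorphism $\Psi$ of $M$. Its cells at resolution $N$ are the preimages under $\Psi$ of the standard cubes of side $1/N$, and the marked points are the preimages of the centres. We denote the matrix (1.1) by $A_N$, its spectral radius by $\lambda_N=\lambda_N(\phi)$, and any of its quasi-ergodic measures by $\nu_N$.

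Fix a smooth $\chi\ge0$, supported in $(-2,2)^d$, with $\sum_{i\in\mathbb Z^d}\chi(x-i)=1$ and $\sum_i i\,\chi(x-i)=x$. A product of tent functions convolved with a narrow even bump will do. Let $\xi_{k,i}$ be independent vectors in $\mathbb R^d$ with a common compactly supported Lipschitz density. Define

$$g=\sum_{k\ge1}g_k,\qquad g_k(x)=2^{-k}\sum_{i\in(\mathbb Z/G_k\mathbb Z)^d}\chi(G_kx-i)\,\xi_{k,i},\qquad G_k=4+\lfloor e^{k^{3/4}}\rfloor .$$

The series converges in $\mathcal C^\infty$, and $g$ is as small as we wish if the $\xi_{k,i}$ are small.

**Definition 2.1.** A property holds for *almost every grid* if, for every grid $\Psi_0$, it holds for $\Psi=\Psi_0+g$ almost surely on the event that $\Psi$ is a diffeomorphism.

Let $\square=[-\frac12,\frac12]^d$. For an invertible matrix $D$, put

$$f_D(e)=\operatorname{Leb}\{y\in\square: Dy\in e+\square\}.$$

Then $f_D(c'-Dc)$ is the transition probability of $D$ from the cell $c+\square$ to the cell $c'+\square$. The function $f_D$ is the density of $DU-U'$, where $U,U'$ are independent and uniform in $\square$. It is positive near $0$ and locally Lipschitz in $(D,e)$.

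For $z\in\Lambda$, set

$$D_j=D\Psi(z_{j+1})\,DT(z_j)\,D\Psi(z_j)^{-1},\qquad f_j=f_{D_j}.$$

Let $D_{i\to j}$ be the resulting cocycle from time $i$ to time $j$, and let $\Pi^s,\Pi^u$ be the projections of its splitting $D\Psi E^s\oplus D\Psi E^u$. Define

$$\kappa=\sum_{n\ge0}\Big(\sup_z\|D_{0\to n}\Pi^s\|+\sup_z\|D_{0\to-n}\Pi^u\|\Big),\qquad R_0=\sqrt d\,\kappa+1,\qquad K=d\log\big(\sqrt d\,(2R_0+1)\big).$$

**Definition 2.2 (Pinning exponent).** For $R\ge R_0$ and phases $\theta=(\theta_0,\dots,\theta_m)\in M^{m+1}$, let

$$a_m(z,\theta)=e^{S_m\phi(z)}\sum_{\substack{c_j\in\theta_j+\mathbb Z^d\\ |c_j|\le R}}\ \prod_{j=0}^{m-1}f_j(c_{j+1}-D_jc_j),\qquad a_m=\sup_{z,\theta}a_m(z,\theta).$$

The *pinning exponent* is $q=q(\phi)=\lim_m\frac1m\log a_m$.

Lemma 3.1 shows that the limit exists and does not depend on $R$. It involves $\Psi$ only through $D\Psi$.

Finally, let $U_j,U_j'$, $j\in\mathbb Z$, be independent and uniform in $\square$. Let $(c_j)$ be the bounded solution of $c_{j+1}-D_jc_j=D_jU_j-U'_{j+1}$, and put

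$$\Delta(z)=\tfrac12\sup_{\omega\in\mathbb Z^d\setminus\{0\}}\big|\mathbb E\,e^{2\pi i\,\omega\cdot c_0}\big|^2. \tag{2.1}$$

This bounded, lower semicontinuous function measures how far $c_0$ is from being uniform modulo $\mathbb Z^d$.

### 2.3. Main results

**Theorem 2.3 (Sharp threshold).** *Assume Hypothesis H. For almost every grid and every continuous $\phi$,*

$$\limsup_{N\to\infty}\log\lambda_N=\max\{P,q\}.$$

*Moreover:*

*(i) If $q<P$, then $\log\lambda_N\to P$. If $\phi$ is also Hölder, then $\nu_N\to\mu_\phi$ in the weak-$^*$ topology.*

*(ii) If $q>P$, then for every $a<q$ the set $\{N:\log\lambda_N>a\}$ has positive lower density. Every limit $\nu$ of $\nu_N$ along a sequence with $\log\lambda_N\to q$ satisfies $\int\Phi\,d\nu\ge q-K$. In particular, $\nu\ne\mu_\phi$ if $\phi$ is Hölder and $h_{\mu_\phi}(T)\ge K$.*

The next result locates the threshold. Suprema are over invariant probability measures on $\Lambda$.

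**Theorem 2.4.** *Assume Hypothesis H. For every grid and every continuous $\phi$,*

$$\sup_\mu\int(\Phi+\Delta)\,d\mu\ \le\ q(\phi)\ \le\ \sup_\mu\int\Phi\,d\mu+K.$$

*Moreover, $q(0)<0$. Finally, $\Delta(z)>0$ whenever neither $D\Psi E^s(z)$ nor $D\Psi E^u(z)$ contains a non-zero rational vector.*

Thus the method fails for equilibrium states of small entropy, and no basic set is exempt.

**Corollary 2.5 (Failure).** *For almost every grid, alternative (ii) holds for every Hölder $\phi$ with $h_{\mu_\phi}(T)<\int\Delta\,d\mu_\phi$. It also holds on a non-empty $\mathcal C^0$-open set of weights.*

Iterating the map multiplies entropy without increasing $K$. This gives a convergent scheme for every Hölder equilibrium state.

**Corollary 2.6 (Convergence).** *For almost every grid the following hold.*

*(i) Let $\phi$ be Hölder and let $p>K/\big(P-\sup_\mu\int\Phi\,d\mu\big)$ be an integer; the denominator is positive. For Ulam's matrices of $T^p$ with weight $S_p\phi$, on an isolating neighbourhood for $T^p$, we have $\frac1p\log\lambda_N\to P$ and $\nu_N\to\mu_\phi$.*

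*(ii) No iteration is needed if $\max_\Lambda\phi-P<|q(0)|$. This includes $\phi=0$ when $\Lambda$ is an attractor, in which case $\mu_\phi$ is the SRB measure.*

**Remark 2.7.** We determine only the upper limit when $q=P$, and we do not describe typical resolutions when $q>P$. For a given $T$, the null set of exceptional grids may contain $\Psi=\mathrm{id}$.

### 2.4. Examples

**2.4.1. A horseshoe with the wrong escape rate and natural measure.** Take $\phi=0$ and a planar affine horseshoe with $L+1$ area-preserving branches. Let the derivative on every branch be diagonal in the basis $(1,1),(1,-1)$. The first vector is expanded by $10$ on branch $0$ and by $20L$ on the other branches. Then

$$e^P=\frac1{10}+\frac{L}{20L}=0.15.$$

Let $D$ be the derivative on branch $0$. In the coordinates $u=x+y$, $s=x-y$ we have $\square=\{|u|+|s|\le1\}$ and $D(u,s)=(10u,s/10)$. Points of $\square$ with $|u|\le0.09$ are mapped into $\square$, so

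$$f_D(0)\ge1-0.91^2=0.1719.$$

The constant sequence $c_j=0$ along the fixed point of this branch gives $q\ge\log f_D(0)>P$. These inequalities persist under $\mathcal C^1$-small changes of $T$ and of $\Psi=\mathrm{id}$. On the standard grid the effect is visible directly: if the fixed point is $(\frac12,\frac12)$, then $\lambda_N\ge0.1719$ for all large odd $N$.

The natural measure is Bernoulli with weights $(\frac23,\frac1{3L},\dots,\frac1{3L})$, so its entropy is at least $\frac13\log L$. For grids close to the identity, $\kappa\le3$ independently of $L$. For large $L$ and almost every such grid, Theorem 2.3(ii) therefore shows that $\nu_N$ does not converge to the natural measure.

**2.4.2. The Hénon repeller.** In the parameter range considered in [BC, Section 2.4.1], the non-wandering set of the Hénon map is hyperbolic and conjugate to the full $2$-shift. Since our results hold for every map, Corollary 2.6(i) applies at each such parameter. On almost every grid, Ulam's method for a high iterate computes the escape rate and the natural measure.

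## 3. The linearised chain

In this section the grid is fixed. The constants are uniform over a small $\mathcal C^2$-neighbourhood of it.

Let $z\in\Lambda$. A cell $Q$ near $z$ has *relative position*

$$c=N\big(\Psi(x_Q)-\Psi(z)\big)\in\theta_N(z)+\mathbb Z^d,\qquad \theta_N(z)=(\tfrac12,\dots,\tfrac12)-N\Psi(z)\in M.$$

In the coordinates $N(\Psi(\cdot)-\Psi(z_j))$, on bounded sets, $T$ becomes $D_j+O(1/N)$ and the density of volume is constant up to a factor $1+O(1/N)$. Hence, if $\phi$ is Lipschitz and $Q,Q'$ have bounded positions $c,c'$ relative to $z_j,z_{j+1}$,

$$A_N(Q,Q')=e^{\phi(z_j)}f_j(c'-D_jc)+O(1/N). \tag{3.1}$$

We use two more formulae. Slicing parallel to a subspace $E$ gives, for bounded Borel sets $X,Y$,

$$\operatorname{Leb}(X\cap D^{-1}Y)\le\frac{(\operatorname{diam}X)^{d-\dim E}(\operatorname{diam}Y)^{\dim E}}{|\det D|_E|}. \tag{3.2}$$

We apply it with $E=D\Psi E^u$. The Jacobian of $D_{0\to m}$ on this space is $e^{S_m\log J^u(z)}$, up to a factor bounded independently of $m$.

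Next, for any $U_j,U'_j\in\square$, the unique bounded solution of $c_{j+1}-D_jc_j=D_jU_j-U'_{j+1}$ is

$$c_j=\sum_{i<j}D_{i\to j}\Pi^sU_i-\sum_{i\ge j}D_{i\to j}\Pi^uU_i-\sum_{i\le j}D_{i\to j}\Pi^sU'_i+\sum_{i>j}D_{i\to j}\Pi^uU'_i. \tag{3.3}$$

In particular $|c_j|\le R_0-1$.

**Lemma 3.1.** *The limit defining $q$ exists, equals $\inf_m\frac1m\log a_m$, and is independent of $R\ge R_0$. It is convex and $1$-Lipschitz in $\phi$. Moreover,*

$$\int_{M^{m+1}}a_m(z,\theta)\,d\theta\le Ce^{S_m\Phi(z)}. \tag{3.4}$$

*Proof.* The sequence $a_m$ is submultiplicative, and $c_j\equiv0$ shows that $a_m\ge e^{-Cm}$. This gives the limit. Each $\frac1m\log a_m(z,\theta)$ is affine and $1$-Lipschitz in $\phi$, which gives the dependence on $\phi$.

If $f_j(c_{j+1}-D_jc_j)>0$, then $c_{j+1}-D_jc_j\in D_j\square-\square$. A sequence contributing to $a_m(z,\theta)$ therefore differs from a sequence (3.3) by a solution of the homogeneous equation that is bounded by $R+R_0$ on $[0,m]$. By hyperbolicity, $|c_j|\le R_0$ except within a bounded number of steps of $0$ and $m$. Those steps contribute a bounded factor, so $q$ does not depend on $R$.

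The integral in (3.4) equals $e^{S_m\phi(z)}\int_{|c_j|\le R}\prod_j f_j(c_{j+1}-D_jc_j)\,dc$. Use $c_0$ and $e_j=c_{j+1}-D_jc_j$ as variables. For fixed $(e_j)$, (3.2) bounds the volume of $\{c_0:|c_0|\le R,\ |c_m|\le R\}$ by $Ce^{-S_m\log J^u(z)}$. Each $f_j$ has integral one, and (3.4) follows. ∎

**Lemma 3.2.** *For every $z\in\Lambda$ and $m\geq1$, we have $a_m\ge C^{-1}e^{S_m(\Phi+\Delta)(z)}$.*

*Proof.* Let $(c_j)$ be the random sequence in (2.1) and put $e_j=c_{j+1}-D_jc_j$. By (3.3), the variables

$$\Pi^sc_0,\quad e_0,\ \dots,\ e_{m-1},\quad \Pi^uc_m$$

are independent. The first and last have bounded densities on the stable and unstable spaces, because they contain the independent summands $-\Pi^sU_0'$ and $-\Pi^uU_m$. The linear map from $(c_0,\dots,c_m)$ to these variables has Jacobian comparable to $e^{S_m\log J^u(z)}$. Hence the density $\varrho$ of $(c_0,\dots,c_m)$ modulo $\mathbb Z^{d(m+1)}$ satisfies

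$$\varrho(\theta)\le Ce^{-S_m\Phi(z)}a_m(z,\theta).$$

Let $\varrho_j$ be its marginals. Subadditivity of entropy and Pinsker's inequality give

$$\log\|\varrho\|_\infty\ge\int\varrho\log\varrho\ge\sum_{j=0}^m\int\varrho_j\log\varrho_j\ge\frac12\sum_{j=0}^m\|\varrho_j-1\|_{L^1}^2\ge\sum_{j=0}^m\Delta(z_j).$$

Since $\Delta\ge0$, the lemma follows. ∎

The phases in Definition 2.2 vary freely in time, whereas a grid gives each point a single phase. We now show that nothing is lost.

**Proposition 3.3 (Closing lemma).** *Let $\phi$ be Lipschitz and $a<q$. There are a point $z\in\Lambda$ of minimal period $p$, phases $(\theta_j)_{j\in\mathbb Z/p\mathbb Z}$, and finitely many $p$-periodic sequences $c_j\in\theta_j+\mathbb Z^d$, all with the same $c_0$, such that*

$$e^{S_p\phi(z)}\sum_{(c_j)}\prod_{j=0}^{p-1}f_j(c_{j+1}-D_jc_j)>e^{pa}.$$

*Proof.* Take $R=R_0$, a small $\varepsilon>0$ and a large prime $p$. We repeatedly use that $a_j\le e^{jq+o(p)}$, uniformly for $j\le p$.

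**Step 1.** *We transfer a heavy family of sequences to a periodic orbit.*

By specification, there is a constant $m_1$ such that every orbit segment of length $m=p-m_1$ is $\delta$-shadowed by a $p$-periodic orbit that also visits a fixed small ball containing no fixed point. Such an orbit has minimal period $p$. Choose $y,\theta$ with $a_m(y,\theta)\ge e^{mq}/2$, and let $z$ be a periodic point shadowing $y$ in this way.

Let $B_j$ be the matrix with entries $e^{\phi(z_j)}f_j(c'-D_jc)$, indexed by the points $c\in\theta_j+\mathbb Z^d$ and $c'\in\theta_{j+1}+\mathbb Z^d$ of norm at most $R$. Let $\widehat B_j$ be the corresponding matrix along $y$. As the norm of a matrix we use the sum of the absolute values of its entries.

Put $I=\{j:\varepsilon p\le j<m-\varepsilon p\}$. By submultiplicativity, $\|\prod_I\widehat B_j\|\ge e^{|I|q-o(p)}$. By (F1), $\|B_j-\widehat B_j\|\le C\zeta^{\varepsilon p}$ on $I$. Telescoping shows that the two products differ by at most $\zeta^{\varepsilon p}e^{|I|q+o(p)}$. Therefore

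$$\Big\|\prod_{j\in I}B_j\Big\|\ge e^{|I|q-o(p)}.$$

**Step 2.** *We find steps of definite probability near both ends.*

Call step $j$ of a sequence *thick* if $f_j(c_{j+1}-D_jc_j)\ge\eta$. Fix $\eta>0$, independent of $\varepsilon$ and $p$, so small that deleting the thick entries of $B_j$ leaves a matrix of norm at most $e^{q-1}$. The sequences on $I$ with no thick step in $[2\varepsilon p,3\varepsilon p)$, or none in $[m-3\varepsilon p,m-2\varepsilon p)$, then have total weight at most $e^{|I|q-\varepsilon p+o(p)}$.

There are only $O(p^2)$ ways to choose a step in each window. So we can fix thick steps $(c_{i-1},c_i)$ and $(c_{i'},c_{i'+1})$ in the two windows such that the sequences through both have total weight at least $e^{|I|q-o(p)}$. Dividing by the bounds for the two outer pieces, the family $\mathcal F$ of sequences from $c_i$ to $c_{i'}$ has total weight at least $e^{(i'-i)q-o(p)}$. Fix also one sequence $(c_j)$ on $I$, of positive weight, through both thick steps.

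**Step 3.** *We steer both ends to $0$.*

Choose $r_0,\eta_0>0$ such that $f_j(v)\ge\eta_0$ for $|v|\le r_0$, along all orbits. The sets $X(e)=\{y\in\square:Dy\in e+\square\}$ satisfy $X(\tau e+(1-\tau)v)\supset\tau X(e)+(1-\tau)X(v)$. Consequently

$$f_j\big(\tau e+(1-\tau)v\big)\ge(1-\tau)^d\eta_0\qquad\text{if } f_j(e)>0,\ |v|\le r_0,\ 0\le\tau\le1. \tag{3.5}$$

For a small $\alpha>0$, put $\tau_{i'}=1$ and $1-\tau_{i'+t}=\min\{1,\alpha(1+\alpha)^{t-1}\}$ for $t\ge1$. Let $\tilde c_j=\tau_jc_j$. By Lipschitz continuity, the step from $\tilde c_{i'}$ to $\tilde c_{i'+1}$ has probability at least $\eta/2$. For the later steps, with $e_j=c_{j+1}-D_jc_j$,

$$\tilde c_{j+1}-D_j\tilde c_j=\tau_{j+1}e_j-(\tau_j-\tau_{j+1})D_jc_j,\qquad 0\le\tau_j-\tau_{j+1}\le\alpha(1-\tau_{j+1}).$$

If $\alpha R\sup\|D_j\|\le r_0$, then (3.5) bounds their probabilities below by $\alpha^d\eta_0$. The sequence reaches $0$ after a bounded number of steps.

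Do the same backwards from time $i$, with $\tau_i=1$ and $\tau_{i-t}=\tau_{i'+t}$. Here one uses $\tilde c_{j+1}-D_j\tilde c_j=\tau_je_j+(\tau_{j+1}-\tau_j)c_{j+1}$ and $\alpha R\le r_0$. Put $\tilde c_j=0$ at all remaining times modulo $p$.

Keep the phases $\theta_j$ for $i\le j\le i'$, and replace the others by $\tilde c_j\bmod\mathbb Z^d$. Every sequence in $\mathcal F$, completed by $\tilde c$, is now periodic and vanishes at time $0$. We have added at most $6\varepsilon p+C$ steps, each of weight bounded below independently of $\varepsilon$ and $p$. The total weight is at least $e^{pq-C\varepsilon p-o(p)}$. This exceeds $e^{pa}$ for small $\varepsilon$ and large $p$. ∎

## 4. Averaging over the grid

Throughout this section $\phi$ is Lipschitz, $\Psi_*$ is a grid, and $\bar q$ is larger than the pinning exponent of $\Psi_*$. Let $\mathcal U$ be a small $\mathcal C^2$-ball about $\Psi_*$.

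A path lies in the *tube* of $z$ if the position of its $j$-th cell relative to $z_j$ has norm at most $R$ for each $j$. The marked points of a bi-infinite path form a $C/N$-pseudo-orbit, which by (F1) is within $C_1/N$ of an orbit in $\Lambda$. Fix $R$ so large that, for all $\Psi\in\mathcal U$, we have $R\ge R_0$ and every path within $(C_1+1)/N$ of an orbit lies in its tube.

For some $j_0$, the grid $\Psi_*$ satisfies $a_{j_0}<e^{j_0\bar q}$. This is an open condition. After shrinking $\mathcal U$, submultiplicativity gives

$$a_j\le Ce^{j\bar q}\qquad(j\ge1,\ \Psi\in\mathcal U). \tag{4.1}$$

Let $\mathcal U_0$ be the concentric ball of one third the radius. Our aim is the following statement.

**Proposition 4.1.** *Almost surely on the event $\Psi_0+g\in\mathcal U_0$, we have $\limsup\log\lambda_N\le\max\{P,\bar q\}$. If $\bar q<P$, then also $\liminf\log\lambda_N\ge P$.*

### 4.1. Random phases

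For large $N$, put

$$\ell=\log N,\qquad m=\lceil\ell^{2/3}\rceil,\qquad r=\lceil\ell^{1/2}\rceil,\qquad n=mr.$$

Choose $k$ with $\ell^2\le N2^{-k}<2\ell^2$, and put $\rho=5\sqrt d/G_k$. Then

$$\log(1/\rho)\asymp\ell^{3/4}\gg m,\qquad n\asymp\ell^{7/6}\gg r^2\log n\gg\ell. \tag{4.2}$$

We condition on $\Psi'=\Psi_0+g-g_k$, and assume that it lies in the ball about $\Psi_*$ of two thirds the radius of $\mathcal U$. For large $N$ this holds whenever $\Psi_0+g\in\mathcal U_0$, and it implies $\Psi'+g_k\in\mathcal U$ for every value of $g_k$. The symbols $\mathbb E$ and $\mathbb P$ now refer to $g_k$ alone. All estimates are uniform in $\Psi'$.

From now on $D_j$, $f_j$ and $a_j$ are computed with $\Psi'$, so they are not random. The phases $\theta_N(z)$ and the relative positions are computed with $\Psi=\Psi'+g_k$. Since $\|g_k\|_{\mathcal C^1}\le N^{-1+o(1)}$, (3.1) gives, inside a tube,

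$$\big|e^{-\phi(z_j)}A_N(Q,Q')-f_j(c'-D_jc)\big|\le N^{-1/2}. \tag{4.3}$$

At each point, some coefficient $\chi(G_kz-i)$ is at least $4^{-d}$. Hence $2^kg_k(z)$ has a density with uniformly bounded support and Lipschitz constant. Comparing its periodisation with a Riemann sum shows that $\theta_N(z)$ has density $1+O(\ell^{-2})$ on $M$. Points at mutual distance at least $\rho$ involve disjoint sets of variables $\xi_{k,i}$, so their phases are independent.

Define the *block weight*

$$w(z)=a_{m-1}\big(z,\theta_N(z_0),\dots,\theta_N(z_{m-1})\big)+N^{-1/3}.$$

Split the times $0,\dots,n-1$ into $r$ blocks of length $m$, and bound the steps between blocks by a constant. Since $C^mN^{-1/2}\le N^{-1/3}$, (4.3) shows that the paths with $n$ steps in the tube of $z$ have total weight at most

$$C^r\prod_{b=0}^{r-1}w(z_{bm}). \tag{4.4}$$

By (4.1) and (3.4),

$$w(z)\le Ce^{m\bar q}\ \text{ always},\qquad \mathbb E\,w(z)\le Ce^{S_m\Phi(z)}\ \text{ if } z_0,\dots,z_{m-1}\text{ are $\rho$-separated}. \tag{4.5}$$

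### 4.2. Counting returns

Let $F\subset\Lambda$ be an invariant set with at most $2rn$ points, possibly empty. Block $b$ of an orbit $z$ is *tied* if it contains a time $t$ such that $z_t$ is at distance less than $\rho$ from $F$, or from some $z_{t'}$ with $0\le t'<t$. Otherwise it is *fresh*. Put

$$\beta(z\,|\,F)=\prod_{b\text{ fresh}}e^{S_m\Phi(z_{bm})}\prod_{b\text{ tied}}e^{m\bar q}.$$

The points in the fresh blocks are $\rho$-separated. By independence and (4.5),

$$\mathbb E\prod_bw(z_{bm})\le C^r\beta(z\,|\,F). \tag{4.6}$$

Let $L=\lceil C_2\ell\rceil$. Let $\mathcal Z$ be a maximal subset of $\Lambda$ whose orbits are pairwise more than $\delta$ apart at some time in $[-L,n+L)$. For large $C_2$, (F1) shows that every orbit in $\Lambda$ is within $1/N$ of an orbit from $\mathcal Z$ at all times in $[0,n]$.

Let $\mathcal S$ be the set of $z\in\Lambda$ such that $T^nz=z$ and $z_0,\dots,z_{n-1}$ are $\rho$-separated.

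**Lemma 4.2.** *For large $N$:*

*(i) $\sum_{z\in\mathcal Z}\beta(z\,|\,\emptyset)\le N^Cn^{Cr}e^{n\max\{P,\bar q\}}$.*

*Suppose also that $\gamma=P-\bar q>0$. Then:*

*(ii) $\sum_{z\in\mathcal S}\beta(z\,|\,F)\le n^{Cr}e^{nP}$. The sum over those $z\in\mathcal S$ with a tied block is at most $n^{Cr}e^{nP-\gamma m}$.*

*(iii) $\sum_{z\in\mathcal S}e^{S_n\Phi(z)}\ge C^{-1}e^{nP}$.*

*Proof.* Let $\Gamma$ be a Lipschitz constant for $T$ and $T^{-1}$. We attach to each $z$ a code, which records the set $J$ of tied blocks and the following data.

- For a fresh block, an element of $E_m$ whose orbit is $\delta/4$-close to the block.
- For a block tied to $F$, a point of $F$ whose orbit is $\rho\Gamma^m$-close to the block. It exists because $F$ is invariant.
- For any other tied block, the delay $s=t-t'\in[1,n]$. Every time $j$ in the block then satisfies $\operatorname{dist}(z_j,z_{j-s})\le\rho\Gamma^m$ and $j-s\ge-m$.
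- For $z\in\mathcal Z$ only, elements of $E_L$ whose orbits are $\delta/4$-close to that of $z$ on $[-L,0)$ and on $[n,n+L)$.

The third case does not occur for $z\in\mathcal S$. By induction on $j$, two points with the same code satisfy

$$\operatorname{dist}(z_j,\tilde z_j)\le\delta/2+2(j+1)\rho\Gamma^m<\delta\qquad(0\le j<n),$$

where the last inequality follows from (4.2). Hence the code determines the point, in $\mathcal Z$ by separation and in $\mathcal S$ by expansivity.

Sum over the codes with a given $J$, using (F3). For $\mathcal S$ the result is at most

$$(3rn\,e^{m\bar q})^{|J|}\,(Ce^{mP})^{r-|J|}.$$

For $\mathcal Z$ there is an extra factor $(\#E_L)^2\le N^C$. Summing over the $2^r$ sets $J$, or over the non-empty ones, proves (i) and (ii).

For (iii), consider an $n$-periodic point outside $\mathcal S$. After a cyclic shift, which costs a factor $n$, we have $\operatorname{dist}(z_0,z_s)<\rho$ for some $1\le s\le n/2$. The segment $[s,s+m)$ then repeats $[0,m)$ up to an error $\rho\Gamma^m$. As above, $z$ is determined by $s$, an element of $E_s$ and an element of $E_{n-s-m}$.

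Lemma 3.2 and (4.1) give $e^{S_m\Phi}\le Ce^{m\bar q}$ on the repeated segment. These points therefore contribute at most $Cn^2e^{nP-\gamma m}=o(e^{nP})$ to the periodic sum in (F3). ∎

### 4.3. Proof of Proposition 4.1

**Step 1.** *The upper bound.*

We may assume $\lambda_N>0$. The number $\lambda_N^n$ is at most the total weight of the paths with $n$ steps in a communicating class of spectral radius $\lambda_N$. Each of these extends to a bi-infinite path, so it lies in the tube of some $z\in\mathcal Z$. By (4.4), (4.6), Lemma 4.2(i) and (4.2),

$$\mathbb E\,\lambda_N^n\le\exp\big(n\max\{P,\bar q\}+o(n)\big).$$

For every $\eta>0$, Markov's inequality gives

$$\mathbb P\big(\log\lambda_N>\max\{P,\bar q\}+\eta\big)\le e^{-\eta n/2}$$

for large $N$. This is summable in $N$, because $n/\log N\to\infty$. Integrating over $\Psi'$ and applying the Borel–Cantelli lemma proves the first assertion.

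Assume from now on that $\gamma=P-\bar q>0$.

**Step 2.** *A lower bound for the trace, and its mean.*

Put $f_j^-=\max\{f_j-N^{-1/2},0\}$. For $z\in\mathcal S$, define

$$W(z)=e^{S_n\phi(z)}\sum_{\substack{c_j\in\theta_N(z_j)+\mathbb Z^d\\ |c_j|\le R,\ c_n=c_0}}\ \prod_{j=0}^{n-1}f_j^-(c_{j+1}-D_jc_j),\qquad Z=\sum_{z\in\mathcal S}W(z).$$

By expansivity, a closed path of length $n$ lies in the tube of at most one $z\in\mathcal S$. Thus (4.3) gives

$$N^d\lambda_N^n\ge\operatorname{tr}A_N^n\ge Z. \tag{4.7}$$

Also, $W(z)$ is bounded by (4.4).

The $n$ phases along $z\in\mathcal S$ are independent, with densities $1+O(\ell^{-2})$, and $n\ell^{-2}\to0$. Hence $\mathbb E\,W(z)$ is at least half the integral of $W(z)$ over uniform phases.

In that integral the restriction $|c_j|\le R$ is redundant by (3.3). The cyclic change of variables $(c_j)\mapsto(c_{j+1}-D_jc_j)$ has Jacobian

$$|\det(I-DT^n(z))|\le Ce^{S_n\log J^u(z)}.$$

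Since $\int f_j^-\ge1-CN^{-1/2}$, we obtain $\mathbb E\,W(z)\ge C^{-1}e^{S_n\Phi(z)}$. By Lemma 4.2(iii),

$$\mathbb E\,Z\ge C^{-1}e^{nP}. \tag{4.8}$$

**Step 3.** *The central moment of order $2r$.*

Expand

$$\mathbb E(Z-\mathbb EZ)^{2r}=\sum_{z^1,\dots,z^{2r}\in\mathcal S}\mathbb E\prod_{i=1}^{2r}\big(W(z^i)-\mathbb EW(z^i)\big).$$

Join two indices if their orbits are at distance less than $\rho$. A term with an isolated index vanishes by independence. In every other term the graph has at most $r$ components. We can therefore reorder the indices so that at least $r$ of them are joined to an earlier index. This costs a factor $(2r)!$.

Let $F_i$ be the union of the orbits of $z^1,\dots,z^{i-1}$, and classify the blocks of $z^i$ using $F_i$. At least $r$ of the orbits have a tied block. The points of all the fresh blocks, taken together, are $\rho$-separated.

Bound $|W-\mathbb EW|$ by $W+\mathbb EW$ and expand the product into $4^r$ terms. In each term use (4.4), then the first bound of (4.5) on tied blocks, and then independence and the second bound on fresh blocks. This gives

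$$\Big|\mathbb E\prod_i\big(W(z^i)-\mathbb EW(z^i)\big)\Big|\le C^{r^2}\prod_{i=1}^{2r}\beta(z^i\,|\,F_i).$$

Choose $r$ indices that are required to have a tied block, in at most $4^r$ ways. Sum successively over $z^{2r},\dots,z^1$ using Lemma 4.2(ii). Each chosen index gains a factor $e^{-\gamma m}$, so

$$\mathbb E(Z-\mathbb EZ)^{2r}\le n^{Cr^2}e^{2rnP}e^{-\gamma mr}.$$

Together with (4.8) and (4.2), this yields

$$\mathbb P\big(Z<\tfrac12\mathbb EZ\big)\le n^{Cr^2}e^{-\gamma n}\le e^{-\gamma n/2}$$

for large $N$, which is summable. Outside this event, (4.7) and (4.8) give $\log\lambda_N\ge P-O(\ell/n)$. The Borel–Cantelli lemma completes the proof. ∎

## 5. Proof of the theorems

### 5.1. The threshold

*Proof of Theorem 2.3.* The quantities $\log\lambda_N$, $P$ and $q$ are $1$-Lipschitz in $\phi$. It therefore suffices to prove the assertions about eigenvalues for a countable dense set of Lipschitz weights. Fix one such weight.

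For each rational $\bar q$, cover the set of grids with $q<\bar q$ by countably many balls $\mathcal U_0$ from Section 4. Proposition 4.1 shows that, for almost every grid, $\limsup\log\lambda_N\le\max\{P,q\}$, and $\log\lambda_N\to P$ if $q<P$.

Let $z\in\Lambda$ have minimal period $p$. For large $k$, the vectors $g_k(z_0),\dots,g_k(z_{p-1})$ are independent and have densities. Almost surely, then, the coordinates of $\Psi(z_0),\dots,\Psi(z_{p-1})$, together with $1$, are linearly independent over $\mathbb Q$. By Weyl's theorem, $(\theta_N(z_j))_{0\le j<p}$ is equidistributed in $M^p$ as $N$ varies. This holds simultaneously for all periodic points, since there are countably many.

Given $a<q$, take $z$ and $\theta$ from Proposition 3.3. If $N$ is large and its phases along $z$ are close enough to $\theta$, then (3.1) shows that some diagonal entry of $A_N^p$ exceeds $e^{pa}$. Hence $\log\lambda_N>a$ on a set of positive lower density. All assertions about eigenvalues follow.

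We turn to the measures. The logarithm of the Perron root is convex in the logarithms of the entries [Kn]. Apply this on the class defining $\nu_N$, and differentiate at $\phi$. For continuous $\psi$ we obtain

$$\log\lambda_N(\phi+\psi)\ge\log\lambda_N(\phi)+\sum_Qu_Qv_Q\,\psi(x_Q)=\log\lambda_N(\phi)+\nu_N(\psi)+o(1). \tag{5.1}$$

By (F1), every limit $\nu$ of $\nu_N$ is supported on $\Lambda$.

Suppose that $q<P$. This inequality persists for $\phi+t\psi$ when $|t|$ is small. Passing to the limit in (5.1) gives $P(\phi+t\psi)\ge P(\phi)+t\nu(\psi)$ for small $t$ of both signs. For Hölder $\phi$, (F2) gives $\nu=\mu_\phi$.

Suppose that $q>P$, and let $\nu$ be a limit along a sequence with $\log\lambda_N\to q$. Then (5.1) gives $q(\phi+t\psi)\ge q(\phi)+t\nu(\psi)$ for small $t>0$. By convexity of $q$, this also holds for $t=1$. Take for $\psi$ a continuous extension of $-\Phi$. Theorem 2.4, proved independently below, gives $q(\phi+\psi)\le K$. Hence $\int\Phi\,d\nu\ge q-K$.

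Finally, if $h_{\mu_\phi}(T)\ge K$, then $q-K>P-h_{\mu_\phi}(T)=\int\Phi\,d\mu_\phi$, so $\nu\ne\mu_\phi$. ∎

### 5.2. Bounds on the pinning exponent

*Proof of Theorem 2.4.* For the lower bound, take logarithms in Lemma 3.2, integrate with respect to $\mu$, and let $m\to\infty$.

For the upper bound, take $R=R_0$. Each $c_j$ has at most $(2R_0+1)^d$ possible values, and (3.2) gives $f_j\le d^{d/2}/|\det D_j|_{D\Psi E^u}|$. Hence $a_m\le Ce^{mK}\sup_ze^{S_m\Phi(z)}$. The bound follows because $\frac1m\sup_zS_m\Phi(z)\to\sup_\mu\int\Phi\,d\mu$.

We next prove that $q(0)<0$. For any phases, the numbers $f_j(c'-D_jc)$ are the transition probabilities of a Markov chain. Start it at a point $c_0$ with $|c_0|\le R$. By (3.2), there is a fixed $j_1$ such that the points $y\in c_0+\square$ with $|D_{0\to j_1}y|>R+\sqrt d$ have volume at least $\frac12$.

The linear orbits of these points visit a bounded number of sequences of cells up to time $j_1$. So one sequence $(c_j)$, with $|c_{j_1}|>R$, is followed by a set $Y$ whose volume is bounded below. Each of its steps has probability at least $\operatorname{Leb}(D_{0\to j}Y)\ge\eta$, for a uniform $\eta>0$. The chain thus leaves the ball of radius $R$ within $j_1$ steps with probability at least $\eta^{j_1}$. This gives $q(0)\le j_1^{-1}\log(1-\eta^{j_1})<0$.

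It remains to show that $\Delta(z)>0$ under the stated condition. By (3.3),

$$\mathbb E\,e^{2\pi i\,\omega\cdot c_0}=\prod_v\frac{\sin(\pi\,\omega\cdot v)}{\pi\,\omega\cdot v}.$$

Here $v$ runs over the non-zero columns of the matrices in (3.3) for $j=0$, and a factor with $\omega\cdot v=0$ equals one. These vectors decay exponentially, so the product vanishes only if $\omega\cdot v\in\mathbb Z\setminus\{0\}$ for some $v$. Each $v$ lies in $D\Psi E^s(z)$ or $D\Psi E^u(z)$, so it is not rational. The group $\{\omega\in\mathbb Z^d:\omega\cdot v\in\mathbb Z\}$ therefore lies in a hyperplane.

For $\omega\in[-H,H]^d$, only $O(\log H)$ of the vectors can satisfy $|\omega\cdot v|\ge1$. The product thus vanishes at $O(H^{d-1}\log H)$ integer points of this box. For large $H$, some $\omega\neq0$ remains. ∎

### 5.3. The corollaries

*Proof of Corollary 2.5.* Theorem 2.4 gives $q\ge P-h_{\mu_\phi}(T)+\int\Delta\,d\mu_\phi$, which proves the first assertion.

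For the second, fix a periodic orbit $O\subset\Lambda$, with invariant measure $\mu_O$. Since $\chi$ reproduces linear functions, the vectors $\nabla\chi(x-i)$ span $\mathbb R^d$ for every $x$. Hence $D\Psi(z)$ has an absolutely continuous law for each $z$. Almost surely, the condition of Theorem 2.4 holds along $O$, and $\int\Delta\,d\mu_O>0$.

Let $\phi_0\le0$ be smooth and vanish exactly on $O$. As $t\to\infty$, the equilibrium states $\mu_{t\phi_0}$ converge to $\mu_O$. Upper semicontinuity of entropy gives $P(t\phi_0)\to-\int\log J^u\,d\mu_O$. On the other hand, for every $t$,

$$q(t\phi_0)\ge-\int\log J^u\,d\mu_O+\int\Delta\,d\mu_O.$$

So $q>P$ for large $t$, and this is an open condition on the weight. ∎

*Proof of Corollary 2.6.* If $P=\sup_\mu\int\Phi\,d\mu$, a maximising measure would be an equilibrium state of zero entropy, contrary to (F2). So the denominator in (i) is positive.

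The map $T^p$ satisfies Hypothesis H on $\Lambda$. For the weight $S_p\phi$, its pressure is $pP$ and its equilibrium state is $\mu_\phi$. Its constant $\kappa$ is a subsum of the one for $T$, so its constant $K$ is no larger. By Theorem 2.4, its pinning exponent is at most

$$p\sup_\mu\int\Phi\,d\mu+K<pP.$$

Applying Theorem 2.3(i) to each of the countably many maps $T^p$ proves (i).

For (ii), the definition gives $q(\phi)\le\max_\Lambda\phi+q(0)<P$, and Theorem 2.3(i) applies. For an attractor, $P(0)=0$ and $\mu_0$ is the SRB measure [B1]. ∎
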